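\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\PoA}{PoA}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dep}{depth}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}[1]{\bigl\langle #1\bigr\rangle}

\title{Network Creation Games:\\ Tight Exponents for Local and Global Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In the network creation game of Fabrikant et al.\ (PODC'03), each of $n$ agents buys edges at price $\alpha$ and also pays the sum of her distances to all other agents. Cord-Landwehr and Lenzner (MFCS'15) restricted new edges to agents within distance $k$. We show that the worst-case price of anarchy of their model is $n^{\Theta(1/\log k)}$ for $2\le k\le 2^{\sqrt{\log n}}$ and $2^{\Theta(\sqrt{\log n})}$ for all larger $k$. This includes the original game, for which the best lower bound was $\Omega(\sqrt{\log n/\log\log n})$. So the upper bound of Demaine et al.\ (PODC'07) is tight up to the constant in the exponent, even at edge prices linear in $n$. We obtain bounds that match in this sense for every $\alpha\le n/13$ and every $k\ge2$. In particular, $k=2$ already gives a constant price of anarchy for $\alpha\le n^{1-\varepsilon}$. For $\alpha>18n$ we prove that all local equilibria are trees, and we determine the price of anarchy up to a constant factor.
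\end{abstract}

\section{Introduction}
Large networks are often built by participants who choose their own links and pursue their own goals. The \emph{Network Creation Game} of Fabrikant et al.~\cite{Fab03} measures how much efficiency is lost in this way. Its agents may link to anybody. Cord-Landwehr \& Lenzner~\cite{CL15} asked what happens if agents know their true cost but can only link to agents within distance $k$. They left an exponential gap between their upper and lower bounds on the price of anarchy. An exponential gap has also remained in the original game, where the first non-constant lower bound is very recent~\cite{ABGL26}. In this paper we close both gaps, up to constant factors in the exponent.

\paragraph{Our Approach.}
For the upper bound we replace one long edge-purchase by a chain of short purchases of different agents. For high edge prices we instead average the loss from an edge-deletion over a suitable part of the network. For the lower bound we prescribe the distances of all agents to a few heavy vertices, and then build a network that realizes them. On a large scale these distances follow a Sierpi\'nski graph, which makes the diameter large. On a small scale they follow a linear code, which makes the current strategy of each agent her unique best response.

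\paragraph{Model and Notation.}
There are $n\ge2$ agents. Agent $u$ chooses a set $S_u$ of other agents and \emph{owns} the edges to them. All edges together form an undirected network $G$ with hop-distance $d$. The cost of $u$ is $\alpha|S_u|+\sum_x d(u,x)$, which is infinite if $G$ is disconnected. The \emph{social cost} is the sum of all costs. Let $N_r(u)$ be the set of agents within distance $r$ of $u$.

A \emph{$k$-local move} replaces $S_u$ by any subset of $N_k(u)\setminus\{u\}$. It is \emph{greedy} if it buys, deletes or swaps a single edge. A connected network is in \emph{$k$-local Nash Equilibrium} ($k$-NE) if no agent can lower her cost by a $k$-local move. It is in \emph{$k$-local Greedy Equilibrium} ($k$-GE) if no greedy $k$-local move does so. Every $k$-NE is a $k$-GE, and both conditions become stronger as $k$ grows. We allow $k=\infty$, which gives the Nash Equilibria (NE) of the original game.

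The \emph{price of anarchy} $\PoA_k(n,\alpha)$ is the largest ratio between the social cost of a $k$-NE and the optimum. The optimum is $\Theta(\alpha n+n^2)$. Equilibria always exist: take a clique for $\alpha\le1$ and a star for $\alpha\ge1$. Logarithms are binary, $x_+=\max\{x,0\}$, and $[P]$ is $1$ if $P$ holds and $0$ otherwise.

\paragraph{Known Results.}
For the original game, Demaine et al.~\cite{De12} proved the upper bound $2^{\cO(\sqrt{\log n})}$, and $2^{\cO(1/\varepsilon)}$ for $\alpha<n^{1-\varepsilon}$. Mihal\'ak \& Schlegel~\cite{MS13} showed that all NE are trees for $\alpha>273n$, and Dippel \& Vetta~\cite{DV24} reached $\alpha>2n$. \`Alvarez \& Messegu\'e~\cite{AM19} proved a constant price of anarchy for $\alpha>(1+\varepsilon)n$. Alimi et al.~\cite{ABGL26} refuted the conjecture that it is always constant. They obtained $\Omega(\sqrt{\log n/\log\log n})$ for infinitely many $n$ and some $\alpha=o(n)$, and a limit superior of at least $\lceil1/\varepsilon\rceil-1$ for $\alpha=n^{1-\varepsilon}$.

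For the variant in which agents pay their maximum distance, Schlegel~\cite{Sch26} proved a lower bound of $2^{\Omega(\sqrt{\log n})}$, using the distance-uniform Hanoi graphs of Lavrov et al.~\cite{LLM}. He noted that his networks are not stable in the sum game and asked for a non-constant lower bound there when $\alpha$ is linear in $n$. This was left open in~\cite{ABGL26}.

Locality was first studied, in a worst-case model, by Bil\`o et al.~\cite{Bil14}. For $k$-NE, Cord-Landwehr \& Lenzner~\cite{CL15} gave the upper bound $\cO(\alpha/k+k)$ for $k\ge2$, and $\cO(n^{1-\varepsilon(\log(k-3)-1)})$ for $k\ge6$ and $\alpha\le n^{1-\varepsilon}$. The latter is constant only if $k$ is exponential in $1/\varepsilon$. They also gave a constant bound for $\alpha\ge12n\log n$. Their lower bound is $\Omega(\log n/k)$.

\paragraph{Our Contribution.}
In Section~\ref{sec:quality} we determine the order of the logarithm of the worst-case price of anarchy for every $k\ge2$. For constant $k$ the lower bound rises from logarithmic to polynomial. For the original game it rises to $2^{\Omega(\sqrt{\log n})}$. This holds for all large $n$ and at linear prices, which answers Schlegel's question. At $\alpha=n^{1-\varepsilon}$ the answer is $2^{\Theta(1/\varepsilon)}$ for every $k\ge2$. Section~\ref{sec:construction} constructs the equilibria behind these lower bounds. The only prices for which we have no matching bounds are $n/13<\alpha\le18n$, where we prove the upper bound alone.

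\section{The Quality of Local and Global Equilibria}\label{sec:quality}
Proofs omitted from this section are in Appendix~\ref{app:quality}. We put
\[
\kappa=\min\bigl\{k,\,2^{\sqrt{\log n}}\bigr\},\qquad
\Lambda=\frac{\log n}{\log(2+\kappa n/\alpha)},\qquad
\tau=\max\Bigl\{1,\,n-\frac{\alpha}{k-1}\Bigr\}.
\]
Our main theorem collects the bounds shown later in this section.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all $n\ge2$, $2\le k\le\infty$ and $\alpha>0$.
\begin{enumerate}
\item If $\alpha\le18n$, then $\PoA_k(n,\alpha)\le C\,2^{C\Lambda}$.
\item If $\alpha\le n/13$, then $\PoA_k(n,\alpha)\ge c\,2^{c\Lambda}$.
\item If $\alpha>18n$, then every $k$-NE is a tree and $\PoA_k(n,\alpha)=\Theta\bigl(1+\frac n\alpha\log\frac n\tau\bigr)$.
\end{enumerate}
All three statements also hold for $k$-GE.
\end{theorem}

\begin{corollary}\label{cor:main}
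For all sufficiently large $n$,
\[
\sup_{\alpha>0}\PoA_k(n,\alpha)=
\begin{cases}
n^{\Theta(1/\log k)} & \text{if } 2\le k\le2^{\sqrt{\log n}},\\
2^{\Theta(\sqrt{\log n})} & \text{if } 2^{\sqrt{\log n}}\le k\le\infty,
\end{cases}
\]
and the same estimate holds at $\alpha=\gamma n$ for every fixed $0<\gamma\le1/13$. For $0<\varepsilon<1$, $n$ large in terms of $\varepsilon$, and every $k\ge2$, we have $\PoA_k(n,n^{1-\varepsilon})=2^{\Theta(1/\varepsilon)}$ up to absolute constant factors.
\end{corollary}
\begin{proof}
We have $\Lambda=\cO(\log n/\log\kappa)$ for $\alpha\le18n$, and $\Lambda=\Theta(\log n/\log\kappa)$ for $\alpha=\gamma n$. The bound in part~3 is $\cO(\log n)$. For $\alpha=n^{1-\varepsilon}$, $\Lambda$ tends to $1/\varepsilon$ uniformly in $k$.
\end{proof}

\noindent The upper bounds use the standard link between diameter and cost (cf.~\cite{Fab03} and \cite[Lemma~19.4]{AGT}).

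\begin{lemma}\label{lem:cost}
The social cost of a $k$-GE of diameter $D$ is $\cO\bigl(1+\frac{Dn}{n+\alpha}\bigr)$ times the optimum.
\end{lemma}

\subsection{High Edge Prices and Tree Networks}
Deletions and $2$-local swaps already exclude cycles at a linear price.

\begin{theorem}\label{thm:tree}
If $\alpha>18n$, then every $2$-GE is a tree.
\end{theorem}

\noindent The next theorem completes part~3 of Theorem~\ref{thm:main}. Its upper bound refines the logarithmic diameter bound for swap-stable trees~\cite{Ehs11,MS12}. Its lower bound refines the binary tree example of~\cite{CL15}.

\begin{theorem}\label{thm:treepoa}
Let $k\ge2$ and $\alpha>18n$. Every tree in $k$-GE has $\cO(1+\frac n\alpha\log\frac n\tau)$ times the optimum cost, and some tree in $k$-NE attains this order.
\end{theorem}

\subsection{Low Edge Prices and General Networks}
We follow the ball-growing method of~\cite{De12}. Its local version in~\cite{CL15} stops at radius about $k$. Chaining purchases lets it continue at every radius. Let $b(r)=\min_u|N_r(u)|$.

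\begin{lemma}\label{lem:growth}
In a $k$-GE with $k\ge2$, every integer $r\ge1$ satisfies $b(9r)>n/2$ or $b(9r)\ge\frac{n\min\{k,r\}}{9\alpha}\,b(r)$.
\end{lemma}
\begin{proof}
Let $|N_{9r}(u)|=b(9r)\le n/2$. Put $m=\lceil8r/k\rceil$, or $m=1$ if $k=\infty$. Then $m\le4r$ and $m\le9r/\min\{k,r\}$. If $d(u,w)=8r$, choose $u=u_0,\dots,u_m=w$ with $d(u_i,u_{i+1})\le k$. Agent $u_i$ does not gain by buying an edge to $u_{i+1}$, so $\sum_x(d(u_i,x)-d(u_{i+1},x)-1)_+\le\alpha$. Summing over $i$ gives
\begin{equation}\label{eq:chain}
\sum_x\bigl(d(u,x)-d(w,x)-m\bigr)_+\le m\alpha .
\end{equation}
Let $W$ be a maximal set of agents at distance $8r$ from $u$ whose pairwise distances exceed $2r$. For $x\notin N_{8r}(u)$, a shortest $u$--$x$ path reaches distance $8r$ from $u$ within distance $2r$ of some $w\in W$. For this $w$, the summand of $x$ in~\eqref{eq:chain} is at least $6r-m\ge2r$. Hence $|W|m\alpha\ge2r\cdot n/2$. The balls $N_r(w)$ with $w\in W$ are disjoint subsets of $N_{9r}(u)$, and the claim follows.
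\end{proof}

\begin{theorem}[Diameter Upper Bound]\label{thm:upper}
For $k\ge2$, every $k$-GE has diameter $2^{\cO(1+\Lambda)}$.
\end{theorem}
\begin{proof}
Let $p=\kappa n/\alpha$. If $p\le18^2$, then $\Lambda=\Omega(\log n)$ and the claim is trivial. Otherwise put $r_0=1$ if $n/\alpha\ge\kappa$, and $r_0=\lceil\kappa\rceil$ if not. For $r\ge r_0$ the factor in Lemma~\ref{lem:growth} is at least $\sqrt p/9\ge2$. So $b(9^ir_0)>n/2$ for some $i=\cO(1+\Lambda)$, and the diameter is at most $2\cdot9^ir_0$. If $r_0>1$, then $p<\kappa^2$ and hence $\Lambda\ge\frac{\log n}{3\log\kappa}\ge\frac{\log\kappa}3$. Thus $r_0=2^{\cO(\Lambda)}$.
\end{proof}

\noindent With Lemma~\ref{lem:cost} this gives part~1 of Theorem~\ref{thm:main}. Part~2 rests on the following theorem, which we prove in Section~\ref{sec:construction}.

\begin{theorem}[Equilibria of Large Diameter]\label{thm:lower}
There is a constant $C_0\ge1$ with the following property. Let $h\ge1$ and $K\ge2$ be integers, let $\alpha\le n/13$, and let $n\ge(Kn/\alpha)^{C_0h}$. Then there is a $K$-NE on $n$ agents with diameter at most $27\cdot2^h$ and social cost $\Omega(2^hn^2)$.
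\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Take $K=\lceil27\kappa\rceil$ and $h=\lfloor\log n/(C_0\log(Kn/\alpha))\rfloor$. Then $h+1=\Omega(\Lambda)$, so there is nothing to prove if $h=0$. Otherwise Theorem~\ref{thm:lower} gives a $K$-NE with $\Omega(2^h)$ times the optimum cost. If $\kappa=k$, it is a $k$-NE because $K\ge k$. If $\kappa=2^{\sqrt{\log n}}$, then $h\le\sqrt{\log n}$ and the diameter is at most $K$. In that case every move is $K$-local, so the network is a NE and hence a $k$-NE.
\end{proof}

\section{Equilibria of Large Diameter}\label{sec:construction}
In this section we prove Theorem~\ref{thm:lower}. Omitted proofs are in Appendix~\ref{app:construction}.

Almost all agents will be \emph{leaves} attached to a few \emph{centers} $z_s$, so only the distances to the centers matter much. The other agents are \emph{hubs} and \emph{connectors}, and connectors buy edges to hubs. Up to a small error, $d(w,z_s)$ will be a term shared by all nearby agents plus an \emph{ideal level} $\varphi_s(w)\in\{-2,-1,0,1\}$. In suitable units, a new edge will save at most about $3$ and cost slightly more. An agent who gives up one of her edges will have no equally cheap way to keep a neighbor of ideal level at most $0$ for every $s$.

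The use of Hanoi-type graphs for the large scale comes from~\cite{LLM}, and buyers placed between passive vertices of such a graph appear in~\cite{Sch26}. Alimi et al.~\cite{ABGL26} point out that an agent who owns all her edges may profit from copying a distant agent. In our network each connector has an edge that she does not own.

\subsection{The Construction}

\paragraph{Parameters.}
Let $\eta=1/40$. We choose a small constant $\delta>0$, then a large constant $C_1$, and then a large $C_0$. Constants hidden in $\cO(\cdot)$ do not depend on these three. Put
\[
q=\bigl\lceil(C_1Kn/\alpha)^2\bigr\rceil,\qquad a=\Bigl\lfloor\frac{\alpha q}{(3+\eta)n}\Bigr\rfloor .
\]
Then $K\le\delta q$ and $1/\delta\le C_1K\sqrt q/4\le a\le q/39$.

\paragraph{Terminals.}
The set of \emph{terminals} is $T=\mathbb Z_q^2$. Write $s\sim t$ if $s\ne t$ and they agree in one coordinate. The \emph{weight} of $X\subseteq T$ is $|X|/(aq)$, and for $f\colon T\to\mathbb R$ we put $\wt f=\frac1{aq}\sum_sf(s)$. We distribute the $q$ \emph{diagonals} $\{(s_1,s_2):s_1+s_2=\text{const}\}$ among the following classes:
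\begin{itemize}
\item nine \emph{deep} classes $\cD_{i,\sigma}$, for $i\in\mathbb Z_3$ and $\sigma\in\{1,2,3\}$, of weight $1$ each;
\item \emph{shallow} classes $\cS_0,\cS_1,\cS_2,\cS_3$ of weights $6,2,2,2$;
\item \emph{neutral} classes $\cN_0,\dots,\cN_3$, which share the other $q-21a$ diagonals as evenly as possible.
\end{itemize}
Each neutral class has at least $q/9$ diagonals, and thus weight at least $4$.

\paragraph{Bases.}
The Sierpi\'nski graph $H$ (see~\cite{KM97}) has as vertices the words of length $h$ over $T$, which we call \emph{bases}. For $t\in T$, each base $v\ne t^h$ has a unique form $v=p\,b\,t^j$ with a word $p$, a letter $b\ne t$ and $j\ge0$. It is adjacent to its \emph{$t$-successor} $v'=p\,t\,b^j$, whose $b$-successor is $v$. There are no other edges, so $H$ has maximum degree at most $q^2$. Define
\[
B_v(s)=20+5\sum_{i:\,v_i\ne s}2^{h-i},\qquad L=15+5\cdot2^h .
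\]
Then $B_v(s)\le L$, $B_{t^h}(t)=20$, and $B_{t^h}(s)=L$ for $s\ne t$. For $v,v'$ as above,
\begin{equation}\label{eq:base}
B_{v'}(t)=B_v(t)-5,\qquad B_{v'}(b)=B_v(b)+5,\qquad B_{v'}(s)=B_v(s)\quad(s\ne t,b).
\end{equation}
Color $H$ greedily so that distinct bases within distance $K+1$ have different colors. This takes $q^{\cO(\min\{h,K\})}$ colors.

\paragraph{States, Names and Labels.}
A \emph{state} consists of a color, a set $M\subseteq T$ with $|M|\le1000$, and a \emph{cap} $e\colon T\to\{-19,\dots,1\}$ such that
\begin{align}
&\textstyle\sum_s(1-e(s))\le1000,\tag{C1}\label{C1}\\
&e(s)+e(t)\ge-20+[s\sim t]\quad\text{for all }s\ne t.\tag{C2}\label{C2}
\end{align}
Put $\supp e=\{s:e(s)<1\}$, a set of size at most $1000$. We identify the states with distinct elements of a smallest possible $\mathbb F_2$-vector space $A$. Thus $|A|=q^{\cO(\min\{h,K\})}$.

Let $J=12|A|^3q^2$. A \emph{name} is a tuple $(i,\sigma,j,x)$ with a \emph{row} $i\in\mathbb Z_3$, a \emph{column} $\sigma\in\{0,1,2,3\}$, an \emph{index} $j\in\{1,\dots,J\}$ and a vector $x=(x_0,x_1,x_2)\in A^3$. Its \emph{label} is the vector $(\theta_i,x)$ in the $j$-th summand of $(\mathbb F_2^2\times A^3)^J$, where $\theta_0,\theta_1,\theta_2$ are the nonzero vectors of $\mathbb F_2^2$. Labels are nonzero, and a name is determined by its label and its column.

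There are $J^2$ pairs consisting of a name $(i,\sigma,j,x)$ and a terminal. We give them distinct \emph{signatures} $(j_0,j_1,j_2,j_3)\in\{1,\dots,J\}^4$ with $j_\sigma=j$. This can be done greedily, since each pair has $J^3$ candidates.

For each diagonal we fix a linear map from the label space to $\mathbb F_2$. The \emph{$s$-bit} of a label is its image under the map of the diagonal that contains $s$.

\begin{lemma}\label{lem:bits}
The maps can be chosen so that in each shallow class
\begin{enumerate}
\item[(a)] every label has $s$-bit $0$ for a fraction $\frac12\pm\delta$ of the terminals $s$, and
\item[(b)] every linearly independent set of at most three labels has all $s$-bits equal to $1$ for at least a tenth of the terminals $s$.
\end{enumerate}
\end{lemma}

\paragraph{Hubs.}
A \emph{hub} is a pair of a base $v$ and a name $(i,\sigma,j,x)$ such that $x_i$ is a state, its color is that of $v$, and its cap satisfies for every $t$
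\begin{equation}
\begin{gathered}
e(t)\ge-15,\quad\text{or else }v=t^h\text{ and one of the following holds:}\\
e(t)=-16;\qquad e(t)=-17\text{ and }\sigma\ne0;\qquad e(t)=-19\text{ and }\sigma=0.
\end{gathered}\tag{C3}\label{C3}
\end{equation}
Every such pair is an agent. A hub with $e(t)=-19$ is a \emph{gate} of $t$. The ideal level of a hub $c$ in row $i$ and column $\sigma$ is
\[
\varphi_s(c)=
\begin{cases}
0\text{ if }s\in\cN_\sigma,\text{ and }1\text{ otherwise,}&\text{for neutral }s,\\
-1\text{ if }s\in\cS_\sigma\text{ and $c$ has $s$-bit }0,\text{ and }1\text{ otherwise,}&\text{for shallow }s,\\
-2\text{ if }s\in\cD_{i,\sigma},\text{ and }0\text{ otherwise,}&\text{for deep }s.
\end{cases}
\]
Here $\cD_{i,0}=\emptyset$. Put $\hat\varphi_s(c)=\max\{\varphi_s(c),0\}$ if $c$ is a gate of some $t\sim s$, and $\hat\varphi_s(c)=\varphi_s(c)$ otherwise. The \emph{level} of $c$ and its intended distance to $z_s$ are
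\[
\ell_s(c)=\min\{\hat\varphi_s(c),e(s)\},\qquad g_s(c)=B_v(s)+\ell_s(c).
\]
We have
\begin{equation}\label{eq:pair}
\ell_s(c)+\ell_t(c)\ge-20+[s\sim t]\qquad(s\ne t).
\end{equation}
Indeed, if both levels equal the caps, this is~\eqref{C2}. Otherwise, say, $\ell_s(c)=\hat\varphi_s(c)\ge-2$. This suffices if $\ell_t(c)\ge-17$. If $\ell_t(c)=-19$, then $c$ is a gate of $t$, and so $\hat\varphi_s(c)\ge-1+[s\sim t]$.

\paragraph{Cells.}
A \emph{cell} consists of twelve hubs, one in each position $(i,\sigma)$, and three \emph{connectors} $u_i$, $i\in\mathbb Z_3$. Connector $u_i$ owns five edges: one to $u_{i+1}$ and one to each hub in row $i$. Let $\rho$ be the distance in this $15$-vertex graph. For distinct hubs, $\rho$ is $2$ within a row and $3$ otherwise.

A pair $(c,t)$ of a hub and a terminal is a \emph{request}, except in two cases: $c$ is a gate of $t$; or $c$ is a gate of some $t_0\ne t$ with $t_0\not\sim t$, and $\ell_t(c)=1$. For each request we create one cell. It has three new connectors, and its hubs are the \emph{requester} $c$ and eleven \emph{responders}. Its purpose is to bring $c$ a step closer to $z_t$.

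Let $v$ and $e$ be the base and the cap of $c$. Each responder $c'$ has $M=\supp e$, and its base and cap $e'$ depend on its position as follows.

\smallskip\noindent\emph{Ordinary cell: $v=t^h$ or $\ell_t(c)\ge-13$.} Choose a position $c^*\ne c$
\begin{itemize}
\item in the row of $c$ and outside column $0$, if $\ell_t(c)\ge-15$;
\item in column $0$ and outside the row of $c$, if $\ell_t(c)=-16$;
\item in column $0$ and in the row of $c$, if $\ell_t(c)=-17$.
\end{itemize}
The responder $c'$ has base $v$ and
\[
e'(t)=\min\{1,\ \ell_t(c)-\rho(c,c^*)+\rho(c^*,c')\},\qquad
e'(s)=\min\{1,\ e(s)+\rho(c,c')\}\quad(s\ne t).
\]
\emph{Crossing cell: $v\ne t^h$ and $\ell_t(c)\in\{-15,-14\}$.} The base of $c'$ is the $t$-successor $v'$ of $v$. With $b$ as in~\eqref{eq:base},
\[
e'(t)=\ell_t(c)+3,\qquad e'(b)=\ell_b(c)-3,\qquad e'(s)=\min\{1,\ e(s)+\rho(c,c')\}\quad(s\ne t,b).
\]

It remains to choose the names of the responders. The hubs in column $\sigma$ get the index $j_\sigma$ from the signature of the name of $c$ and the terminal $t$. We choose their three vectors $x$ to have sum zero. This is possible with the prescribed states even if one of the vectors is given, because the other two hubs read their states from different coordinates. Hence \emph{the three labels in each column of a cell sum to zero}.

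\begin{lemma}\label{lem:cell}
The prescribed caps satisfy \eqref{C1}--\eqref{C3}, so the responders exist. In the cell of a request $(c,t)$, any two hubs $c',c''$ satisfy $|g_s(c')-g_s(c'')|\le\rho(c',c'')$ for all $s$, and some responder $c^*$ satisfies $g_t(c^*)=g_t(c)-\rho(c,c^*)$.
\end{lemma}

\paragraph{Centers and Leaves.}
For each $t$ we add a center $z_t$, and every gate of $t$ buys an edge to $z_t$. So far there are $n_0\le q^{\cO(h)}$ agents. Since $C_0$ is large, $n\ge q^3(n_0+2q^2)$. The remaining agents are leaves. Each leaf has one edge, which is owned by a center. We distribute them so that every center has $m+1$ or $m+2$ leaves, for some integer $m$. This completes the network $G$. We have
\begin{equation}\label{eq:price}
n-q^2m\le n/q^3\le m\qquad\text{and}\qquad\frac{\alpha}{maq}=3+\eta+\cO(\delta).
\end{equation}
The base of a connector is that of her requester. The base of $z_t$ and of its leaves is $t^h$. Thus adjacent agents have equal or adjacent bases.

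\subsection{Distances}
For a connector $u$ we put
\[
g_s(u)=\min_c\{g_s(c)+\rho(u,c)\},\qquad\varphi_s(u)=\min_c\{\varphi_s(c)+\rho(u,c)\},
\]
where $c$ ranges over the hubs of her cell. For centers we put $g_t(z_t)=0$, $g_s(z_t)=L+[s\sim t]$ for $s\ne t$, and $\varphi_s(z_t)=0$ for all $s$. At a leaf, both $g_s$ and $\varphi_s$ are one more than at its center. We write $g(w)$ and $\varphi(w)$ for these values as functions of $s$.

\begin{lemma}\label{lem:dist}
For every agent $w$ and every terminal $s$ we have $d(w,z_s)=g_s(w)$.
\end{lemma}
\begin{proof}
As $g_s(z_s)=0$, it suffices to show that $g_s$ changes by at most $1$ along every edge, and that every agent other than $z_s$ has a neighbor with smaller $g_s$.

Inside cells the first property follows from Lemma~\ref{lem:cell} and the definition of $g_s$ on connectors. A gate $y$ of $t$ has $g_t(y)=1$, and by~\eqref{eq:pair} it has $L-1+[s\sim t]\le g_s(y)\le L+1$ for $s\ne t$. So the property holds on the edge $yz_t$. It is clear for the edges of leaves.

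Leaves and connectors have the second property by definition. If $(c,s)$ is a request, then by Lemma~\ref{lem:cell} the neighbor of $c$ in its cell has value at most $g_s(c^*)+\rho(c,c^*)-1=g_s(c)-1$. If it is not a request, then $c$ is a gate whose center has a smaller value. Finally, consider $z_t$ with $t\ne s$. The cap with $e(t)=-19$, $e(s)=-1+[s\sim t]$ and all other values $1$ belongs to some gate of $t$. This gate has value $g_s(z_t)-1$.
\end{proof}

\noindent In particular $G$ is connected. Since $g_s\le L+2$, its diameter is at most $2L+4\le27\cdot2^h$. Leaves of different centers are at distance at least $L$, so the social cost is $\Omega(2^hn^2)$. Only stability is left to prove. For this we may replace distances by ideal levels.

\begin{lemma}\label{lem:approx}
If $u$ has base $v$ and $w\in N_K(u)$, then $\wt{|g(w)-B_v-\varphi(w)|}=\cO(\delta)$.
\end{lemma}

\noindent Each column of a cell contains a hub with $s$-bit $0$, since its three labels sum to zero. So a connector $u$ in row $i$ has
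\[
\varphi_s(u)=
\begin{cases}
1&\text{for neutral }s,\\
\text{the $s$-bit of her hub in column }\sigma&\text{for }s\in\cS_\sigma,\\
-[i'=i]&\text{for }s\in\cD_{i',\sigma}.
\end{cases}
\]
Hence $\varphi\le1$ for all agents. Let $\nu(w)=\wt{(-\varphi(w))_+}$. The class weights and Lemma~\ref{lem:bits}(a) give
\begin{equation}\label{eq:nu}
\nu(w)=
\begin{cases}
3+\cO(\delta)&\text{for hubs and connectors,}\\
0&\text{for centers and leaves.}
\end{cases}
\end{equation}
For a connector $u$, the shallow classes, the deep classes of her row, and the other deep classes each contribute about $6$ to
\begin{equation}\label{eq:18}
\wt{1-\varphi(u)}=18+\cO(\delta).
\end{equation}

\subsection{Stability}
Let an agent $u$ change her strategy from $S$ to $S'\ne S$, where $S'\subseteq N_K(u)$. We show that the change $\Delta$ in her cost is positive. We may assume that the network stays connected and that $u$ buys no edge which another agent already owns. Let $d'$ be the new distance. A shortest path does not return to $u$, so for $x\ne u$
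\begin{equation}\label{eq:first}
d'(u,x)\ge1+\min\{d(w,x):w\text{ is a neighbor of $u$ after the move}\}.
\end{equation}
Fix $m$ leaves other than $u$ at each center. The distance from $u$ to such a leaf changes exactly as the distance to its center does, except that a leaf in $S'\setminus S$ may save up to $2$ more. By~\eqref{eq:price} there are at most $m$ other agents, and each gets closer by less than $K$. Therefore
\begin{equation}\label{eq:delta}
\Delta\ge\alpha(|S'|-|S|)+m\sum_s\bigl(d'(u,z_s)-d(u,z_s)\bigr)-mK-2|S'\setminus S|.
\end{equation}
We mostly work with $\bar\Delta=\Delta/(maq)$. On this scale an edge costs $3+\eta+\cO(\delta)$, the sum over $s$ becomes $\wt\cdot$, and the last two terms are $\cO(\delta)(1+|S'\setminus S|)$.

\begin{lemma}\label{lem:passive}
If $u$ is a leaf, a center, or a hub that is not a gate, then $\Delta>0$.
\end{lemma}
\begin{proof}
A center must keep the edges to her leaves, and the other agents in question own nothing. So $S'\supsetneq S$. A new edge $uw$ contributes a saving of at most $\wt{(g(u)-1-g(w))_+}$. By Lemma~\ref{lem:approx} and $\varphi(u)\le1$, this is at most $\nu(w)+\cO(\delta)$. Hence $\bar\Delta\ge(\eta-\cO(\delta))|S'\setminus S|>0$.
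\end{proof}

\begin{lemma}\label{lem:connector}
If $u$ is a connector, then $\Delta>0$.
\end{lemma}
\begin{proof}
Let $u^-$ be the connector who owns an edge to $u$, and let $u^+$ be the third connector of the cell. After the move, the neighbors of $u$ are $W=S'\cup\{u^-\}$. Let $P$ be the weight of the set of terminals $s$ with $\varphi_s(w)=1$ for all $w\in W$. Let $Z$ be the number of centers and leaves in $S'$. By~\eqref{eq:nu},
\[
\wt{\min_{w\in W}\varphi(w)}\ge P-\sum_{w\in W}\nu(w)\ge P+3Z-(3+\cO(\delta))(|S'|+1).
\]
Using \eqref{eq:18}--\eqref{eq:delta} and Lemma~\ref{lem:approx}, we obtain
\begin{align*}
\bar\Delta&\ge(3+\eta)(|S'|-5)+\wt{1-\varphi(u)}+\wt{\min_{w\in W}\varphi(w)}-\cO(\delta)(|S'|+1)\\
&\ge\eta(|S'|-5)+P+3Z-\cO(\delta)(|S'|+1).
\end{align*}
This is positive if $|S'|\ge6$. Since $5\eta=1/8$, it is also positive if $Z\ge1$ or $P\ge1/5$. So assume $|S'|\le5$, $Z=0$ and $P<1/5$. We show that $S'=S$, which is a contradiction.

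Among hubs and connectors, only the hubs of column $\sigma$ have ideal level below $1$ on $\cN_\sigma$. Hence $S'$ contains a hub $c_\sigma$ of each column $\sigma$, and at most one further agent.

Fix $\sigma$. Consider the labels of those hubs of column $\sigma$ that lie in $W$ or are adjacent to a connector in $W$. There are at most three. If they all have $s$-bit $1$ for some $s\in\cS_\sigma$, then $s$ counts towards $P$. As $\cS_\sigma$ has weight at least $2$, Lemma~\ref{lem:bits}(b) shows that this set of labels is linearly dependent. Labels are nonzero vectors over $\mathbb F_2$, so there are exactly three and they sum to zero. In particular they have the same index.

This holds for all four columns. So $S'$ has a fifth element $w$, which is a connector, and the cells of $w$ and $u^-$ have the same signature. Their requests thus have the same name and terminal. The bases of the two requesters have the same color and are within distance $K$ in $H$, so they are equal. Hence the cells coincide and $w=u^+$.

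Now $c_\sigma$ has the same label as the hub of $u$ in column $\sigma$, since both labels complete the same zero sum. These two hubs have the same name, and their bases are within distance $K+1$. So they are equal, and $S'=S$.
\end{proof}

\begin{lemma}\label{lem:gate}
If $u$ is a gate, then $\Delta>0$.
\end{lemma}
\begin{proof}
Let $u$ be a gate of $t$ with cap $e$ and set $M$, so that $S=\{z_t\}$. Put $\cN=\cN_1\cup\cN_2\cup\cN_3$ and
\[
R=\{s\in\cN:\ s\not\sim t,\ s\notin M\cup\supp e\}.
\]
Then $t\notin R$ and $|\cN\setminus R|=\cO(q)$. For $s\in R$ we have $\ell_s(u)=1$, so $g_s(u)=L+1$ and $(u,s)$ is not a request.

We claim that $g_s(w)=L+1$ for every $s\in R$ and every connector $w$ adjacent to $u$. If $u$ is the requester of the cell of $w$, then the cell is ordinary by~\eqref{eq:pair}, its terminal is not $s$, and $e(s)=1$. If $u$ is a responder, then the cell is ordinary with terminal $t$, since the cap $-19$ arises in no other way. Its requester has cap $1$ at $s$ because $s\notin M$. In both cases all hubs of the cell have base $t^h$ and cap $1$ at $s$. Thus $g_s(w)=L+\varphi_s(w)=L+1$, as claimed. By~\eqref{eq:first}, every $s\in T$ now satisfies
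\begin{equation}\label{eq:gate}
d'(u,z_s)\ge\min\Bigl\{g_s(u)+[s\in R],\ 1+\min_{w\in S'}g_s(w)\Bigr\}.
\end{equation}

Let $P$ be the weight of the set of $s\in\cN$ with $\varphi_s(w)=1$ for all $w\in S'$. Let $\beta(w)=\wt{(\varphi(u)-1-\varphi(w))_+}$, which is at most $\nu(w)$. Since $\varphi(u)=0$ on the deep classes, hubs in columns $1,2,3$ have $\beta(w)\le2+\cO(\delta)$. By \eqref{eq:delta}, \eqref{eq:gate} and Lemma~\ref{lem:approx},
\[
\bar\Delta\ge(3+\eta)(|S'|-1)+P-\sum_{w\in S'}\beta(w)-\cO(\delta)(|S'|+1).
\]
Suppose that $S'$ contains a center, or a hub from each of the columns $1,2,3$. Then $\sum\beta(w)\le3(|S'|-1)+\cO(\delta)|S'|$, and so $\bar\Delta>0$ if $|S'|\ge2$. If $S'$ contains neither, then $P\ge4$ and again $\bar\Delta>0$.

Only $S'=\{z_{t'}\}$ with $t'\ne t$ remains. By~\eqref{eq:gate}, no center other than $z_{t'}$ gets closer, and $z_{t'}$ gets closer by less than $K$. Every $z_s$ with $s\in R$ and $s\sim t'$ gets farther away. To count these, pick a coordinate in which $t$ and $t'$ differ. The $q-1$ other terminals that share this coordinate with $t'$ lie on distinct diagonals, and at most one of them satisfies $s\sim t$. So at least $q/3-\cO(1)$ of them lie in $R$. Now~\eqref{eq:delta} gives $\Delta\ge m(q/3-\cO(1)-2K)-2>0$.
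\end{proof}

\noindent By Lemmas~\ref{lem:passive}--\ref{lem:gate}, every $K$-local strategy-change strictly increases the cost of the agent who makes it. This proves Theorem~\ref{thm:lower}.

\section{Conclusion and Open Problems}
The effect of locality depends strongly on the edge price. For $\alpha\le n^{1-\varepsilon}$, radius $2$ gives a constant price of anarchy, just as unrestricted moves do. When $\alpha$ is a small constant times $n$, a constant radius causes a polynomial loss, and even unrestricted agents can lose a factor of $2^{\Theta(\sqrt{\log n})}$. Above $18n$ the loss is at most logarithmic.

We have not located the transition inside the window $n/13<\alpha\le18n$. For the original game, our result and~\cite{AM19} place it between $n/13$ and $(1+o(1))n$. We have also not determined the constants in the exponents, such as the exact polynomial order for $k=2$. Finally, our equilibria depend on edge ownership. They therefore do not settle the diameter of swap equilibria in which either endpoint may swap an edge~\cite{ADHL13}.

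\appendix
\section{Proofs Omitted from Section~\ref{sec:quality}}\label{app:quality}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
An edge $uw$ that is not a bridge lies on a cycle of length at most $2D+1$, as a breadth-first tree from $u$ shows. If its owner $u$ deletes it, then $d(u,x)$ grows by at most $2D$, and only if all shortest $u$--$x$ paths use $uw$. So there are at least $\alpha/(2D)$ such agents $x$. These sets are disjoint for different edges of $u$, so $u$ owns at most $2Dn/\alpha$ non-bridges. There are fewer than $n$ bridges. The social cost is therefore at most $\alpha n+3Dn^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Suppose that a $2$-GE $G$ contains a cycle. We direct each edge away from its owner. For an edge $f$ with owner $u$, let $\lambda_x(f)$ be the increase in $d(u,x)$ when $f$ is deleted. Then $\sum_x\lambda_x(f)\ge\alpha$. As $\alpha>n$, there are no triangles.

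Let the \emph{core} be obtained by repeatedly removing vertices of degree one. Every agent \emph{hangs at} her nearest core vertex. Let $\omega(w)$ be the number of agents that hang at $w$, including $w$. From now on, degrees and leaving edges refer to the core.

\medskip\noindent\emph{A minimal set.} Let $U$ be a smallest set of core vertices that contains a cycle and has at most two leaving edges. The whole core is a candidate, so $U$ exists. A nonempty set that induces a forest has at least two leaving edges, and at least three if it contains a vertex of degree at least $3$. With minimality this gives:
\begin{quote}
$(\ast)$ A proper subset of $U$ that contains a cycle or a vertex of degree at least $3$ has at least three leaving edges.
\end{quote}
Suppose that $U$ splits into two nonempty parts joined by at most one edge. Their numbers of leaving edges then sum to at most $4$. But one part contains a cycle and has at least three, and the other has at least two. Hence $G[U]$ is connected and each of its edges lies on a cycle inside $U$.

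\medskip\noindent\emph{Few edges point to vertices of degree two.} Let $f$ be an edge of $G[U]$ from $u$ to a vertex $w$ of degree $2$, and let $w'$ be the other core neighbor of $w$. Let $F=\{x:\lambda_x(f)>0\}$. Since $\lambda_x(f)\le|U|$, we have $|F|\ge\alpha/|U|$. The $2$-local swap of $uw$ for $uw'$ moves the agents hanging at $w$ one step away from $u$. It brings the other agents of $F$ one step closer and increases no other distance. So $\omega(w)\ge|F|/2\ge\alpha/(2|U|)$.

There are thus at most $2|U|n/\alpha$ such vertices $w$, and at most two edges point to each. Let $X$ be the set of edges of $G[U]$ that point to a vertex of degree at least $3$. Since $G[U]$ has at least $|U|$ edges,
\begin{equation}\label{eq:X}
\sum_x\sum_{f\in X}\lambda_x(f)\ge\alpha|X|\ge(\alpha-4n)|U|.
\end{equation}

\noindent\emph{The total loss is small.} We show that $\sum_{f\in X}\lambda_x(f)\le14|U|$ for every $x$. With~\eqref{eq:X} this gives $\alpha\le18n$, a contradiction.

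Replacing $x$ by the vertex at which it hangs, we may assume that $x$ is in the core. Take a breadth-first tree of the core rooted at $x$, and let $T_u$ be the subtree of $u$. If $\lambda_x(f)>0$, then $f$ joins its owner to her parent. Call $u$ \emph{relevant} if she owns her parent edge $f$ and $f\in X$. For such $u$, let $r(u)$ be the least depth of a vertex of $T_u$ incident with an edge other than $f$ that leaves $T_u$. Since $f$ lies on a cycle in $U$, $r(u)$ exists and is at most the largest depth in $U$. By walking down to that edge, crossing it and walking up to $x$, we see that
\[
\lambda_x(f)\le2\bigl(r(u)-\dep(u)+1\bigr).
\]
Call a relevant $u$ \emph{alive at $j$} if $\dep(u)\le j\le r(u)$. It suffices to show that there are at most $7|U|$ pairs $(u,j)$ with $u$ alive at $j$.

Fix $j$, and let $n_j$ be the number of vertices of $U$ at depth $j$. The vertices alive at $j$ form a forest under the ancestor relation. For each such $u$, let $W_u$ be $T_u$ without the subtrees of the alive proper descendants of $u$. These sets are connected and disjoint, and each meets $U$. As at most two edges leave $U$, all but at most two of them are contained in $U$. Let $W_u\subseteq U$.
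\begin{itemize}
\item If $u$ has no child in the forest, then $W_u=T_u$ contains a vertex of depth $j$.
\item If $u$ has exactly one child $u'$, then $W_u$ contains the tree parent of $u'$, which has degree at least $3$. By $(\ast)$, some edge other than the parent edges of $u$ and $u'$ leaves $W_u$. It leaves $T_u$ or enters $T_{u'}$. Since $r(u),r(u')\ge j$, its endpoint in $W_u$ has depth at least $j-1$. As $\dep(u)\le j-1$, the set $W_u$ contains a vertex of depth $j-1$.
\end{itemize}
A forest has no more vertices with several children than vertices with none. So at most $2n_j+n_{j-1}+4$ vertices are alive at $j$. Since $G[U]$ is connected, at most $|U|$ values of $j$ occur. The total is at most $7|U|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:treepoa}]
\emph{Upper bound.} Root the tree at a centroid, so that every proper subtree $T_v$ has at most $n/2$ vertices. Let $v$ have depth at least $2$ and parent $p$. Then $p$ owns the edge $pv$. Otherwise $v$ could swap it to the parent of $p$, gaining $n-|T_p|\ge n/2$ and losing less than $|T_p|$. Since $p$ does not gain by swapping $pv$ to a child $v'$ of $v$, we have $|T_{v'}|\le|T_v|/2$. Thus every vertex $w$ has depth at most $1+\log(n/|T_w|)$.

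Let $u$ be a vertex of maximum depth $D$, where we may assume $D\ge2$. Put $j=\min\{k,D\}$ and let $w$ be the $(j-1)$-th ancestor of $u$. An edge from $u$ to the parent of $w$ would save at least $(j-1)(n-|T_w|)$, so this number is at most $\alpha$. Hence $j-1\le2\alpha/n$. If $D>k$, we also get $|T_w|\ge\tau$. In both cases $D\le1+2\alpha/n+\log(n/\tau)$, and Lemma~\ref{lem:cost} gives the claim.

\medskip\noindent\emph{Lower bound.} If $\tau>n/100$, a star suffices. Otherwise $k$ is finite and
\[
\alpha\ge(k-1)(n-\tau)\ge(k-1)n/2.
\]
We build a rooted tree on $n$ vertices recursively. A tree on at most $2\lceil\tau\rceil+2$ vertices is a star rooted at its center. A larger one is a root with two subtrees whose sizes differ by at most one. Parents own all edges. Every star has at least $\tau$ leaves. The stars contain at least half of the agents and lie at depth $\log(n/\tau)-\cO(1)$. So the social cost is $\Omega(\alpha n+n^2\log(n/\tau))$.

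A deviating agent $u$ must keep an edge into the subtree of each of her children. Each child is a centroid of its subtree, and hence a best endpoint for a single such edge. So $u$ cannot gain without extra edges. No distance drops by more than $k-1$, so two or more extra edges do not pay.

With one extra edge, $u$ gains in only one component of the tree minus $u$. If $u$ is not a leaf, this component has at most $n-\tau$ vertices. If $u$ is a leaf, an edge inside her star saves $1$, and any other edge brings no vertex of her star closer. In each case she saves at most $(k-1)(n-\tau)\le\alpha$. So the tree is in $k$-NE.
\end{proof}

\section{Proofs Omitted from Section~\ref{sec:construction}}\label{app:construction}

\begin{proof}[Proof of Lemma~\ref{lem:bits}]
Choose the maps independently and uniformly at random. On a given diagonal, a label has bit $0$ with probability $1/2$, and an independent set of at most three labels has all bits $1$ with probability at least $1/8$. Each shallow class has at least $2a$ diagonals. For $\delta\le1/40$, Hoeffding's inequality shows that each requirement fails with probability at most $2\exp(-4\delta^2a)$. There are $q^{\cO(K)}$ requirements, and $a\ge C_1K\sqrt q/4$. For large $C_1$ the union bound is below $1$.
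\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Let $e'$ be the cap of a responder $c'$. All its values are at most $1$.

\emph{Conditions \eqref{C3} and \eqref{C2} in an ordinary cell.} For $s\ne t$ we have $e'(s)\ge-15$ unless $c$ is a gate of $s$. In that case $c$ is in column $0$, the other hubs of its row get $-17$, and the rest get $-16$. These values are allowed.

Now consider $t$. If $\ell_t(c)\ge-15$, then all responders except $c^*$ get at least $-15$. The position $c^*$ is outside column $0$ and gets $\ell_t(c)-2\ge-17$, which is at least $-15$ if $v\ne t^h$. If $\ell_t(c)\in\{-16,-17\}$, then $v=t^h$. The position $c^*$ is in column $0$ and gets $-19$, the other responders in its row get $-17$, and the rest get $-16$. This proves~\eqref{C3}.

Caps other than that at $t$ do not decrease, so we need to check~\eqref{C2} only for pairs $s,t$. It holds if one of the two new caps is $1$. Otherwise $e'(t)\ge\ell_t(c)-\rho(c,c')$ and $e'(s)\ge\ell_s(c)+\rho(c,c')$, so it follows from~\eqref{eq:pair}.

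\emph{Conditions \eqref{C3} and \eqref{C2} in a crossing cell.} By~\eqref{eq:pair}, $e(s)\ge\ell_s(c)\ge-6$ for all $s\ne t$. So $e'(t)\in\{-12,-11\}$, $-9\le e'(b)\le-2$, and all other caps are at least $-4$. This gives~\eqref{C3}, and it gives~\eqref{C2} for all pairs but $t,b$. For that pair, $e'(t)+e'(b)=\ell_t(c)+\ell_b(c)$, and~\eqref{eq:pair} applies.

\emph{Condition \eqref{C1}.} The summand of $t$, and in a crossing cell that of $b$, is at most $20$ in $e'$. Every other summand stays zero or drops by at least one. If at least $40$ of them drop, the sum does not increase. Otherwise the new sum is at most $41\cdot20\le1000$.

\emph{The values $g_s$.} Call a function on the twelve hubs \emph{Lipschitz} if its differences are bounded by $\rho$. The function $\hat\varphi_s$ is Lipschitz, since its values differ by at most $2$. Consider a terminal $s$ other than $t$ and, in a crossing cell, other than $b$. On all twelve hubs, including $c$, we have
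\[
g_s=B_v(s)+\min\{\hat\varphi_s,\ e(s)+\rho(c,\cdot)\}.
\]
In an ordinary cell we likewise have
\[
g_t=B_v(t)+\min\{\hat\varphi_t,\ \ell_t(c)-\rho(c,c^*)+\rho(c^*,\cdot)\}.
\]
A minimum of Lipschitz functions is Lipschitz. The second formula also gives $g_t(c^*)\le g_t(c)-\rho(c,c^*)$, and hence equality.

In a crossing cell, $e'(t)$ and $e'(b)$ are at most $-2$, so they equal the levels. By~\eqref{eq:base}, every responder $c'$ has $g_t(c')=g_t(c)-2$ and $g_b(c')=g_b(c)+2$. Both functions are Lipschitz, and any responder in the row of $c$ serves as $c^*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $v'$ be the base of $w$. We first show that $\sum_s|g_s(w)-B_{v'}(s)-\varphi_s(w)|=\cO(q)$. For a hub, each summand is at most $20$. It vanishes unless $s\in\supp e$ or the hub is a gate of some $t\sim s$, which leaves at most $1000+2q$ terminals. For a center or a leaf the sum is $20+2(q-1)$. For a connector, the summand is at most the sum of $|g_s(c)-B_{v'}(s)-\varphi_s(c)|$ over the twelve hubs $c$ of her cell. Their bases are equal or adjacent to $v'$, so the bound for hubs and~\eqref{eq:base} give $\cO(q)$.

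The bases $v$ and $v'$ are within distance $K$ in $H$. By~\eqref{eq:base}, $\sum_s|B_v(s)-B_{v'}(s)|\le10K=\cO(q)$. Dividing the total by $aq$ gives $\cO(1/a)=\cO(\delta)$.
\end{proof}

\end{document}
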